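\documentclass[a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\Report}{\textsf{Report}}
\newcommand{\Update}{\textsf{Update}}
\newcommand{\eps}{\varepsilon}
\newcommand{\load}{\operatorname{load}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\age}{\operatorname{age}}
\newcommand{\occ}{\mathrm{occ}}
\newcommand{\C}{\mathcal{C}}

\title{Tight Bounds for Interleaved String Indexing in Streams\\ and Dynamic Range Reporting in One Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A string index works in \emph{real time} if it spends constant time on every character of the text and of the patterns. Such indexes are now known for a single growing text over any integer alphabet. We study the \emph{interleaved streaming string indexing problem}, in which the characters of many texts and many patterns arrive in an arbitrary order, and we show that here real-time indexing is impossible. If the strings have total length $n$ and each character is processed in time $t_u$, then deciding whether a pattern occurs takes time $\Omega(\log(\log\log n/\log t_u))$. This holds for three letters, with randomization, and with unlimited space. We match the bound for every $t_u\geq(\log\log n)^4$.

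The result follows from a cell-probe lower bound for dynamic range reporting in one dimension. Over a universe of size $U$, amortized insertion time $t_u$ forces query time $\Omega(\log(\log\log U/\log t_u))$. In particular, the $O(\log\log\log U)$ query time that Mortensen, Pagh and P\u{a}tra\c{s}cu obtained in 2005 is optimal for their update time, as they conjectured. To our knowledge, no superconstant lower bound was known for this problem. The proof turns any fast dynamic range reporting structure into a static predecessor structure with the same query time, up to a constant factor.
\end{abstract}

\section{Introduction}
In the \emph{string indexing problem} we store a text so that the occurrences of a given pattern can be listed quickly. When texts and patterns are streamed, the relevant cost is the worst-case time spent on a single character. This paper determines what happens to the query time when the streams are \emph{interleaved}, so that the indexed texts keep changing while a pattern arrives.

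Bille, Fischer, G{\o}rtz, Pedersen and Stordalen~\cite{BFGPS23} index a sliding window of size $w$ over one stream in $O(\log w)$ time per character with high probability. In their model a pattern suspends the text until the pattern is complete, and they ask what can be done without this restriction. For a single growing text, Breslauer and Italiano~\cite{BI13} and Kopelowitz~\cite{Kop12} obtained doubly logarithmic time per character. Kucherov and Nekrich reached constant time, first for constant-size alphabets~\cite{KN17} and recently, with high probability, for all integer alphabets~\cite{KN26}. Takagi et al.~\cite{TIABH20} index many texts that grow in an arbitrary order, with amortized bounds. In all of these solutions the text stands still during a query.

A second problem turns out to govern the interleaved setting. In \emph{dynamic range reporting in one dimension} we maintain a set of integers from a universe of size $U$, and a query asks for the elements of the set in an interval. Predecessor search solves it in $O(\log\log U)$ time, but range reporting is easier than predecessor search. The static problem has a linear-space solution with constant query time~\cite{ABR01}. For the dynamic problem, Mortensen, Pagh and P\u{a}tra\c{s}cu~\cite{MPP05} achieved $O(\log\log U)$ update time and $O(\log\log\log U)$ query time, along with a trade-off for slower updates. They conjectured that their solution is optimal, and supported this with a bit-probe lower bound for a related greater-than problem. We know of no earlier cell-probe bound that excludes constant time for both operations.

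We prove that their query time is optimal for every update time of at least $\log\log U$. From this we derive the optimal query time of interleaved string indexing. In particular, the real-time indexes above have no counterpart for interleaved streams.

\subsection{Setup and Results}\label{sec:setup}
The \emph{interleaved streaming string indexing (ISSI) problem} is to maintain a collection of nonempty strings of total length at most $n$. Each string is either a \emph{text} or a \emph{pattern}. The following operations arrive in any order.
\begin{itemize}
\item $\Update(X,c)$: append the character $c$ to the text or pattern $X$, creating $X$ if it is new.
\item $\Report(P)$: list the occurrences of the pattern $P$ in the current texts.
\end{itemize}
A solution has \emph{update time} $t_u$ and \emph{query time} $t_q$ if, in every fixed sequence of operations, each $\Update$ takes expected time at most $t_u$ and each $\Report$ with $\occ$ occurrences takes expected time at most $t_q+O(\occ)$. These bounds are per operation and are not amortized. We use a word RAM with $\Theta(\log n)$-bit words and allow an initialization that depends only on $n$.

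\begin{theorem}\label{thm:strings}
For the ISSI problem the following holds.
\begin{enumerate}
\item[(a)] Every solution with update time $t_u\geq2$ has query time
\[
t_q=\Omega\left(\log\left(2+\frac{\log\log n}{\log t_u}\right)\right).
\]
This holds for an alphabet of size three and for any amount of space. It also holds if only the last $w\geq\log n$ characters of each text are indexed.
\item[(b)] For every $t_u\geq(\log\log n)^4$ there is a solution over integer alphabets with update time $O(t_u)$, query time $O(\log(2+\log\log n/\log t_u))$, and $O(n\log n)$ space.
\end{enumerate}
\end{theorem}

Hence some operation must take $\Omega(\log\log\log n)$ time, and constant query time costs $(\log n)^{\Omega(1)}$ time per character. Part (a) also applies to time bounds that hold with high probability, and to the convention of~\cite{BFGPS23} in which the last character of a pattern triggers the report.

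Our main result is the lower bound behind part (a). In the \emph{range emptiness problem} we insert $\ell$-bit keys into an initially empty set, and a query asks whether an interval contains a key. A \emph{prefix query} is the special case that asks whether some key starts with a given bit string.

\begin{theorem}\label{thm:range}
Consider a randomized cell-probe data structure for range emptiness over a universe of size $U=2^\ell$, with cells of $b$ bits, where $\ell\leq b\leq\ell^{O(1)}$. Suppose that insertions take $t_u\geq2$ expected amortized probes, and that each query takes $t_q$ expected probes and is correct with probability at least $2/3$. Then
\[
t_q=\Omega\left(\log\left(2+\frac{\log\log U}{\log t_u}\right)\right).
\]
This holds for any amount of space, without deletions, and with only prefix queries.
\end{theorem}

For $t_u\geq\log\log U$, Theorem~\ref{thm:range} matches the upper bound of~\cite{MPP05}, which uses linear space and also supports deletions and reporting. Since errors are allowed, the theorem covers approximate range filters as well.

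\subsection{Techniques}
Static range emptiness is easy, so the proof must exploit the cost of insertions. Take a batch of recently inserted random keys, and choose $B\gg t_u$ prefixes of each key. Before the batch the queries for these prefixes were negative, and now they are positive. We show that most of them learn this from a cell that the batch wrote and that hardly any other query reads. The batch wrote only about $t_u$ cells per key, so different prefixes of the same key must share such cells. We then show that the same sharing occurs, in a suitable memory state, for a random key that was \emph{never inserted}.

This sharing lets us find the longest match of a string. If a long prefix and a short prefix probe the same rare cell, then the cell can be located from the short prefix alone. We can therefore attach a label to it in advance, and a random extension of the short prefix will probably find the label. By hashing, we make every query of a static predecessor problem look like a random extension of the point where it leaves the trie of the stored keys. The labels then solve the predecessor problem.

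For this to work at every depth of the trie, we arrange the query lengths in a $B$-ary tree. A tree of height $J=\Theta(\log\ell/\log B)$ fits in an $\ell$-bit key. We thus solve predecessor search on keys with $J$ digits, which takes $\Omega(\log J)$ probes by a theorem of P\u{a}tra\c{s}cu and Thorup~\cite{PT06,PT07}.

Several ingredients have precedents. Grouping cells by the time of their last write is the chronogram method of Fredman and Saks~\cite{FS89}. Separating frequently and rarely probed cells is used in lower bounds for dynamic membership~\cite{YZ10,VZ13,IP12}. Storing the written cells of a dynamic structure in a static dictionary goes back to Miltersen~\cite{Mil94}, and our tree of lengths mirrors the upper bound of~\cite{MPP05}. The new steps are the sharing lemma and its use for predecessor search.

\subsection{Outline}
Section~\ref{sec:prelim} fixes the model and states the known results that we use. Section~\ref{sec:sharing} proves the sharing lemma, and Section~\ref{sec:range} uses it to prove Theorem~\ref{thm:range}. Section~\ref{sec:strings} proves both parts of Theorem~\ref{thm:strings}.

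\section{Preliminaries}\label{sec:prelim}
Logarithms are in base two. We write $x[1,i]$ for the prefix of length $i$ of a string $x$, and $x^-$ for $x$ without its last character.

\paragraph{The Cell-Probe Model}
The memory consists of $b$-bit cells with $b$-bit addresses, and the cost of an operation is the number of cells it reads or writes. Nothing outside the memory is retained between operations. All operations have free access to a shared random string $\rho$ and are deterministic given $\rho$. The initial memory may be any function of $\rho$. Amortized insertion time $t_u$ means that the first $j$ insertions of any fixed sequence cost at most $jt_u$ in expectation. We always run a query on its own copy of a memory state, so writes by queries play no role.

Fix $\eps=1/100$. Given a structure as in Theorem~\ref{thm:range}, keep a constant number of independent copies, stop the query of each copy after $\lceil12t_q\rceil$ probes, and return the majority answer. This changes $t_u$ and $b$ by at most constant factors. Now every query makes at most $t=O(\lceil t_q\rceil)$ probes on \emph{every} memory state, and after any fixed sequence of insertions it errs with probability at most $\eps$. We call such a structure \emph{normalized}.

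\paragraph{Predecessor Search}
The predecessor of $q$ in a set $Y$ is the largest element of $Y$ that is at most $q$, if there is one. We use the following case of the optimal trade-off for the static problem.

\begin{lemma}[P\u{a}tra\c{s}cu and Thorup~\cite{PT06,PT07}]\label{lem:pred}
Let $\kappa\leq b$ be even, $m=2^{\kappa/2}$, $S\geq m$, and $\alpha=\log(Sb/m)$. A randomized data structure that stores any set of $m$ integers of $\kappa$ bits in $S$ cells of $b$ bits, and answers each predecessor query correctly with probability at least $2/3$, needs $\Omega(\log(\kappa/\alpha))$ probes per query.
\end{lemma}

The preprocessing and the query algorithm may share random bits.\footnote{For the structures we build, whose error is at most $0.13$, the shared bits can also be removed. By Chernoff and union bounds, a fixed list of $2^{O(\kappa)}$ random strings works for all sets and queries, and for each set some $O(\kappa)$ strings from the list work for all queries. Store one structure for each of these strings, together with its index, and let the query pick one at random. The error stays below $1/3$ and $\alpha$ grows by $O(\log\kappa)$.} By Yao's minimax principle, to obtain such a structure it suffices to achieve the error bound on average for every distribution on pairs $(Y,q)$. We also use static dictionaries with $O(1)$ cells per entry and $O(1)$ probes per lookup~\cite{FKS84}.

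\paragraph{Information}
A short message says little about a typical one of many independent variables. We need this standard fact in the following form.

\begin{lemma}\label{lem:info}
Let $X_1,\ldots,X_A$ be independent samples from a distribution $\mu$, let $Z$ be independent of them, and let $V$ be any random variable with entropy $H(V)$. Let $i$ be uniform in $\{1,\ldots,A\}$ and let $X'$ be a sample from $\mu$, both independent of everything else. Then $(i,Z,V,X_{<i},X_i)$ and $(i,Z,V,X_{<i},X')$ have total variation distance at most $\sqrt{H(V)/A}$.
\end{lemma}
\begin{proof}
By independence and the chain rule,
\[
\sum_{j=1}^A I(X_j;Z,V,X_{<j})=\sum_{j=1}^A I(X_j;V\mid Z,X_{<j})\leq H(V).
\]
By Pinsker's inequality, the distance conditioned on $i=j$ is at most the square root of the $j$th term. The claim follows from the concavity of the square root.
\end{proof}

\paragraph{Tools for the Upper Bound}
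The following results are needed only for Theorem~\ref{thm:strings}(b). None of the bounds is amortized.
\begin{enumerate}
\item[(T1)] For $2\leq B\leq\log n$, a set of $O(\log n)$-bit integers can be maintained in linear space with insertions and deletions in expected $O(B\log\log n)$ time, so that finding an element in an interval, or deciding that there is none, takes $O(\log(2+\log_B\log n))$ time~\cite{MPP05}.
\item[(T2)] Consider a list of $O(n)$ elements, each with at most one color. Inserting an element next to a given one, coloring an element, and finding the nearest element of a given color before a given element can each be done in expected $O(\log\log n)$ time and linear space~\cite{Kop12}.
\item[(T3)] A list of at most $M$ elements can be given increasing integer labels of magnitude $O(M)$ in $O(M)$ space, with $O(\log^2M)$ worst-case time, including relabeling, per insertion or deletion~\cite{Wil92}.
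\item[(T4)] Suppose that there are $O(n)$ initially empty cups. In each round, one unit of water is removed from the fullest cup (or all of its water, if it has less), and then at most one unit is distributed arbitrarily among the cups. Then every cup always holds $O(\log n)$ units~\cite{DS87,ABFGGP03}.
\end{enumerate}

\section{Shared Cells}\label{sec:sharing}
This section shows that queries for different prefixes of a random key tend to probe a common cell that few other queries probe. We build a memory state that lies between the states before and after a batch of insertions. This state is close enough to the final state to answer most negative queries, but it contains almost no information about the batch.

A \emph{bundle} $(x;p_1,\ldots,p_B)$ consists of a key $x$ and $B$ prefixes of $x$. Let $\mu$ be a distribution on bundles. A \emph{random query} is the prefix query $p_r$, for a bundle drawn from $\mu$ and a uniform $r\in\{1,\ldots,B\}$. A bundle or query is \emph{fresh} if it is drawn independently of everything else. We say that $\mu$ is \emph{$\eta$-diffuse} if, for every fixed key $y$, a random query is a prefix of $y$ with probability at most $\eta$.

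Given $\rho$ and a memory state $M$, let $\load_M(c)$ be the probability that a fresh random query probes the cell $c$ when it is run on $M$. The loads sum to at most $t$.

Fix a normalized structure and integers $N\geq1$ and $B\geq t_u/\eps$. Assume that $t,B\leq b$ and that $b$ is sufficiently large. Define
\begin{equation}\label{eq:params}
F=b^4,\qquad g=\lceil t/\eps\rceil,\qquad L=2NF^{3g},
\end{equation}
and assume that $\mu$ is $(\eps/L)$-diffuse.

\subsection{The Hybrid Memory}
Draw $L$ independent bundles from $\mu$ and an independent uniform integer $\tau\in(L/2,L]$. Insert the keys of the first $\tau$ bundles, and let $M$ be the resulting memory. For $j\leq L/2$, each of the $L$ insertions is among the last $j$ performed with probability at most $2j/L$. Therefore
\begin{equation}\label{eq:writes}
\mathbb{E}[\text{number of cells written by the last $j$ insertions}]\leq2jt_u.
\end{equation}
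Let $\age(c)$ be the least $j$ such that one of the last $j$ insertions wrote $c$, or $\infty$ if there is none. Define
\[
\rank(c)=\min\{\age(c),\,1/\load_M(c)\}.
\]
The $g$ intervals $(NF^{3e},NF^{3e+3}]$ with $0\leq e<g$ are disjoint, and a query probes at most $t$ cells. So there is a fixed $e$ such that, with $A=NF^{3e+1}$,
\begin{equation}\label{eq:gap}
\Pr[\text{a fresh random query on $M$ probes a cell with rank in }(A/F,AF^2]]\leq t/g\leq\eps.
\end{equation}
Here and below, probabilities are over all random choices, including $\rho$. Note that $N\leq A\leq L/2$.

The last $A$ insertions form the \emph{batch}. Let $X_1,\ldots,X_A$ be their bundles, let $W$ be the set of cells they write, and let $M_0$ be the memory just before the batch. Let $\Pi$ be the set of cells with rank at most $A/F$. By~\eqref{eq:writes} and the bound on the total load,
\begin{equation}\label{eq:pi}
\mathbb{E}|\Pi|\leq(2t_u+t)A/F\leq3bA/F.
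\end{equation}
The \emph{hybrid memory} $M^*$ agrees with $M$ on $\Pi$ and with $M_0$ elsewhere. Thus $M^*$ and $M$ differ only in cells of $W\setminus\Pi$. Also, $M^*$ differs from the initial memory only in written cells, and the expected number of these is at most $Lt_u$.

Call a cell \emph{rare} if $\load_{M^*}(c)<1/(AF)$. At most $tAF$ cells are not rare.

\subsection{Fresh Queries}
Call a query \emph{quiet} if, when it is run on $M^*$, it answers ``empty'' and every cell it probes is rare or belongs to $\Pi$. We claim that
\begin{equation}\label{eq:quiet}
\Pr[\text{a fresh random query is quiet}]\geq1-4\eps.
\end{equation}
Run the query on $M$. Each of the following events has probability at most $\eps$.
\begin{enumerate}
\item The query is a prefix of an inserted key. The bound holds because $\mu$ is $(\eps/L)$-diffuse.
\item The data structure gives the wrong answer.
\item The query probes a cell with rank in $(A/F,AF^2]$. The bound is~\eqref{eq:gap}.
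\item The query probes a cell that has rank above $AF^2$ and is not rare. There are at most $tAF$ such cells, and each has $\load_M(c)<1/(AF^2)$, so the probability is at most $t/F\leq\eps$.
\end{enumerate}
If none of these events occurs, the query answers ``empty'' on $M$, and each cell it probes either belongs to $\Pi$, or is rare and has age above $A$. All these cells have the same content in $M$ and $M^*$. The run on $M^*$ is then identical to the run on $M$, which proves~\eqref{eq:quiet}.

\subsection{Queries from the Batch}
Let $Z$ consist of $\rho$, $\tau$, and the bundles that precede the batch. Let $V$ consist of the addresses in $\Pi$ and their contents in $M$. The pair $(Z,V)$ determines $\Pi$ and $M^*$, and hence which cells are rare and which queries are quiet. There is a prefix-free encoding of $V$ with $(2b+1)|\Pi|+1$ bits, so~\eqref{eq:pi} gives $H(V)\leq10b^2A/F=10A/b^2$. Since $\sqrt{10}/b\leq\eps$, Lemma~\ref{lem:info} yields the following \emph{exchange property}. For uniform $i$, replacing $X_i$ by a fresh bundle changes the probability of any event determined by $(i,Z,V,X_{<i},X_i)$ and an independent index $r$ by at most $\eps$.

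Let $p_{i,r}$ be the $r$th query of $X_i$. Call the pair $(i,r)$ \emph{good} if
\begin{enumerate}
\item[(G1)] $p_{i,r}$ is quiet;
\item[(G2)] on $M^*$, no rare cell is probed both by $p_{i,r}$ and by a query of $X_1,\ldots,X_{i-1}$;
\item[(G3)] $p_{i,r}$ answers ``nonempty'' on $M$.
\end{enumerate}
Choose $(i,r)$ uniformly, and first replace $X_i$ by a fresh bundle. Then (G1) fails with probability at most $4\eps$ by~\eqref{eq:quiet}. The queries of the earlier bundles probe at most $ABt$ rare cells, so (G2) fails with probability at most $ABt/(AF)\leq\eps$. By the exchange property, (G1) and (G2) hold for the actual $X_i$ with probability at least $1-6\eps$. The key of $X_i$ was inserted, so (G3) fails with probability at most $\eps$. Hence $(i,r)$ is good with probability at least $1-7\eps$.

For a good pair, the query $p_{i,r}$ gives different answers on $M^*$ and $M$. Its run on $M^*$ must therefore probe a cell where the two memories differ. Let $c(i,r)$ be the first such cell. It belongs to $W\setminus\Pi$, so it is rare by (G1).

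Order the good pairs lexicographically. At most $|W|$ of them are the first with their value of $c(i,r)$. By~\eqref{eq:writes}, a uniform pair is of this kind with probability at most $2At_u/(AB)\leq2\eps$. Every other good pair $(i,r)$ has the same cell as an earlier good pair $(i',r')$. By (G2) we must have $i'=i$, and so $r'<r$.

Thus, with probability at least $1-9\eps$, the query $p_{i,r}$ shares a rare cell on $M^*$ with an earlier query of its own bundle. This event is determined by $(Z,V,X_i,r)$. Using the exchange property once more, it has probability at least $1-10\eps$ for a fresh bundle. The next lemma records what we have shown.

\begin{lemma}[Sharing lemma]\label{lem:sharing}
Consider a normalized structure, with $B\geq t_u/\eps$, with $t,B\leq b$, and with $b$ sufficiently large. Let $N\geq1$, let $F$ and $L$ be as in~\eqref{eq:params}, and let $\mu$ be $(\eps/L)$-diffuse. From $\mu$, $\rho$, and additional independent random bits one can generate a memory state $M^*$ such that the following holds.
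\begin{enumerate}
\item[(i)] In expectation, $M^*$ differs from the initial memory in at most $Lt_u$ cells.
\item[(ii)] For a fresh bundle $(x;p_1,\ldots,p_B)$ and a uniform $r$, with probability at least $1-10\eps$ there are an index $r'<r$ and a cell $c$ with $\load_{M^*}(c)<1/(NF)$ such that both $p_r$ and $p_{r'}$ probe $c$ on $M^*$.
\end{enumerate}
\end{lemma}

\section{The Range Emptiness Problem}\label{sec:range}
We now build a static predecessor structure from a normalized structure for prefix queries. Let $B=\lceil t_u/\eps\rceil$, and let $J$ be the largest integer with $B^{J+1}\leq\sqrt{\ell}$.

Theorem~\ref{thm:range} is trivial when $\log\ell/\log t_u$ is bounded by a constant, since a query must read the memory with constant probability. So we assume that $J$, and hence $\ell$, is sufficiently large. Then $J=\Theta(\log\ell/\log t_u)$, and we must show that $t=\Omega(\log J)$. We may also assume that $t\leq\log\ell$. Set
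\[
a=2\lceil\log^2\ell\rceil,\qquad\kappa=Ja,\qquad m=2^{\kappa/2},\qquad N=mJ2^a,
\]
and define $F$ and $L$ by~\eqref{eq:params}. Since $b\leq\ell^{O(1)}$ and $t\leq\log\ell$,
\begin{equation}\label{eq:size}
L=m\,2^{O(a)}=2^{O(\log^3\ell)}.
\end{equation}

Fix any distribution on pairs $(Y,q)$, where $Y$ is a set of $m$ integers of $\kappa$ bits and $q$ is a query. We describe the structure for a given $Y$, and from now on $q$ is drawn from its conditional distribution given $Y$.

\subsection{Encoding}
View a $\kappa$-bit integer as a string of $J$ \emph{digits} of $a$ bits each. The set $\C$ of \emph{codewords} consists of the elements of $Y$, and of all digit strings $v$ of length at most $J$ such that $v^-$ is a prefix of an element of $Y$ but $v$ is not. No codeword is a proper prefix of another, and $|\C|\leq N$. Each query $q$ has exactly one codeword as a prefix, and this codeword determines the predecessor of $q$. Let $\pi(v)$ be the probability that the codeword of $q$ is $v$.

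\paragraph{The Length Tree}
View an $\ell$-bit key as a string of $\lfloor\sqrt\ell\rfloor$ \emph{characters} of $\lambda=\lfloor\sqrt\ell\rfloor$ bits each, with any remaining bits set to zero. The \emph{length tree} is the complete $B$-ary tree of height $J$. It has at most $B^{J+1}\leq\sqrt\ell$ nodes. We identify each node with its number in preorder, starting from $0$ at the root, and we use this number as a prefix length. We need two properties of this numbering.
\begin{itemize}
\item Every node is larger than its parent.
\item Every leaf in the subtree of an earlier sibling of a node $\nu$ is smaller than $\nu$.
\end{itemize}
Let $\nu^-$ denote the parent of $\nu$.

For every node $\nu$ of depth $j\geq1$ and every string $u$ of $j$ digits, let $h(u,\nu)$ be an independent uniformly random string of $\nu-\nu^-$ characters. Define
\[
\Phi(u,\nu)=\Phi(u^-,\nu^-)\,h(u,\nu),
\]
where $\Phi$ maps the empty string and the root to the empty string. Then $\Phi(u,\nu)$ has exactly $\nu$ characters. Let $h_0$ be the collection of those values $h(u,\nu)$ for which $u$ is a proper prefix of a codeword.

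\paragraph{The Bundles}
For fixed $h_0$, define a distribution $\mu$ on bundles as follows.
\begin{enumerate}
\item Draw a codeword $v$ from $\pi$ and a uniform node $\nu$ of depth $|v|-1$.
\item Let $x$ be $\Phi(v^-,\nu)$ followed by independent uniform characters.
\item For $r=1,\ldots,B$, draw a uniform leaf $z_r$ in the subtree of the $r$th child of $\nu$, and let $p_r=x[1,z_r]$.
\end{enumerate}
A random query from $\mu$ has the following equivalent description, which we call $(*)$.
\begin{quote}
Draw $v$ from $\pi$ and, independently, a uniform leaf. Let $\nu$ be the ancestor of the leaf at depth $|v|-1$. Extend $\Phi(v^-,\nu)$ by uniform characters to the length given by the leaf.
\end{quote}
The extension has at least one character, so $\mu$ is $2^{-\lambda}$-diffuse. By~\eqref{eq:size} we have $2^{-\lambda}\leq\eps/L$, and Lemma~\ref{lem:sharing} applies.

\subsection{Data Structure}
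The shared random bits are $\rho$, the function $h$, and a uniform leaf $z$, all independent. Let $\nu_j$ be the ancestor of $z$ at depth $j$, so that $\nu_J=z$. The preprocessing generates $M^*$ by Lemma~\ref{lem:sharing}. It is important that this step uses neither $z$ nor any value of $h$ outside $h_0$.

For a codeword $v$, let $Q_v$ be the set of prefix queries
\[
\Phi(v,\nu_{|v|})[1,z'],
\]
where $z'$ ranges over the leaves in the subtrees of the earlier siblings of $\nu_{|v|}$. These prefixes exist because $z'<\nu_{|v|}$. Let $C_v$ be the set of cells that the queries of $Q_v$ probe on $M^*$. Call $v$ \emph{likely} if $\pi(v)\geq\eps/N$. We store two static dictionaries.
\begin{itemize}
\item The \emph{memory dictionary} holds the address and content of every cell in which $M^*$ differs from the initial memory. If there are more than $Lt_u/\eps$ such cells, the construction fails and we store nothing.
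\item The \emph{label dictionary} holds every address that belongs to $C_v$ for exactly one likely codeword $v$. Its label consists of $v$ and the predecessor determined by $v$.
\end{itemize}
Each entry fits in $O(1)$ cells, since $\kappa\leq b$. The total number of cells is
\begin{equation}\label{eq:space}
S=O(Lt_u+NB^Jt)=m\,2^{O(a)}.
\end{equation}

\subsection{Queries}
Given $q$, compute $p=\Phi(q,z)$ from the shared random bits and simulate the prefix query $p$ on $M^*$. To read a cell, consult the memory dictionary. If the cell is absent, use its initial content, which is determined by $\rho$. Look up every probed address in the label dictionary as well. If some label has a codeword that is a prefix of $q$, return the predecessor in that label. This takes $O(t)$ probes, and any answer returned in this way is correct. It remains to show that we usually find a label. Let $v$ be the codeword of $q$.

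\paragraph{Reaching a Cell of $C_v$}
The string $p$ is $\Phi(v^-,\nu_{|v|-1})$ followed by the strings $h(q[1,j],\nu_j)$ for $|v|\leq j\leq J$. Each such $q[1,j]$ has $v$ as a prefix, so it is not a proper prefix of a codeword. These values of $h$ therefore lie outside $h_0$, and they are uniform even given $h_0,\rho,M^*,z$ and $q$. Consequently, given $h_0,\rho$ and $M^*$, the triple $(v,z,p)$ is distributed as in $(*)$. That is, it is distributed as $(v,z_r,p_r)$ for a fresh bundle and a uniform $r$.

In a bundle, a query $p_{r'}$ with $r'<r$ equals $p_r[1,z_{r'}]$, and $z_{r'}$ lies in the subtree of an earlier sibling of the depth-$|v|$ ancestor of $z_r$. So Lemma~\ref{lem:sharing}(ii) shows that, with probability at least $1-10\eps$, the query $p$ shares a cell of load less than $1/(NF)$ with a query $p[1,z']$, for some leaf $z'$ in the subtree of an earlier sibling of $\nu_{|v|}$. Since $p$ starts with $\Phi(v,\nu_{|v|})$, this second query belongs to $Q_v$. In this event, let $c$ be the first cell probed by $p$ that satisfies
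\[
c\in C_v\qquad\text{and}\qquad\load_{M^*}(c)<1/(NF).
\]

\paragraph{Avoiding Collisions}
Condition on $h_0,\rho,M^*,z,q$ and on all values $h(u,\cdot)$ where $u$ has $v$ as a prefix. This fixes $c$. For a codeword $v'\neq v$, the string $h(v',\nu_{|v'|})$ is still uniform. Hence the query of length $z'$ in $Q_{v'}$ is distributed as the query in $(*)$, conditioned on the codeword $v'$ and the leaf $z'$. In $(*)$ this choice has probability $\pi(v')B^{-J}$. A union bound over $z'$ gives
\[
\sum_{v'\neq v}\pi(v')\Pr[c\in C_{v'}]\leq B^J\load_{M^*}(c).
\]
The probability that $c$ belongs to $C_{v'}$ for some likely $v'\neq v$ is therefore at most
\[
\frac{N}{\eps}\cdot\frac{B^J}{NF}=\frac{B^J}{\eps F}\leq\eps.
\]

\paragraph{Total Error}
The codeword $v$ is unlikely with probability at most $\eps$, because $|\C|\leq N$. The construction fails with probability at most $\eps$, by Lemma~\ref{lem:sharing}(i) and Markov's inequality. If $c$ exists, there is no collision, $v$ is likely, and the construction succeeds, then $c$ carries the label of $v$ and we answer correctly. The total error probability is at most $13\eps=0.13$.

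The distribution on $(Y,q)$ was arbitrary, so Lemma~\ref{lem:pred} applies. By~\eqref{eq:space} we have $\alpha=\log(Sb/m)=O(a)$, and hence $\kappa/\alpha=\Omega(J)$. It follows that $t=\Omega(\log J)$. This completes the proof of Theorem~\ref{thm:range}.

\section{The ISSI Problem}\label{sec:strings}
For the lower bound, we load all possible keys and queries as strings in advance, so that a single character performs an insertion. For the upper bound, we keep all prefixes of all strings in a sorted list, so that the occurrences of a pattern form an interval.

\subsection{Lower Bound}
Let $\ell=\lfloor\frac12\log n\rfloor$, use the alphabet $\{0,1,\#\}$, and let $x^R$ denote the reverse of $x$. Given a solution to the ISSI problem, first stream the text $x^R$ for every $x\in\{0,1\}^\ell$, and the pattern $p^R\#$ for every bit string $p$ of length at most $\ell$. The total length is $O(\ell2^\ell)=o(n)$. This sequence of operations is fixed, so the resulting memory is a function of the random bits. We use it as the initial memory of a range emptiness structure.

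To insert $x$, append $\#$ to the text $x^R$, unless a flag shows that this has already been done. The pattern $p^R\#$ then occurs in some text if and only if an inserted key starts with $p$. To answer the prefix query $p$, run $\Report(p^R\#)$ for at most $10t_q$ steps. Answer ``empty'' if and only if it finishes without an occurrence. By Markov's inequality the error probability is at most $1/10$.

Insertions take $O(t_u)$ expected probes, queries take $O(t_q)$ probes, and cells have $\Theta(\ell)$ bits. Theorem~\ref{thm:range} now gives Theorem~\ref{thm:strings}(a). No text is longer than $\ell+1$, so a window of size $w\geq\log n$ makes no difference.

The two variants mentioned in Section~\ref{sec:setup} follow in the same way. If the last character of a pattern triggers the report, we hold back the $\#$ of each pattern until its query. If each time bound only holds with probability $1-1/n$, we abort any operation after the loading phase that exceeds its bound. At most $2^\ell+1$ such operations matter for a query, so this adds $o(1)$ to the error probability.

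\subsection{Data Structure}
The upper bound combines (T1) with backward search~\cite{FM05} and two-level list labeling~\cite{DS87}. Let $2\leq B\leq\log n$ be a parameter.

Give each text its own new start symbol, which we treat as an ordinary letter. Represent each pattern $P$ by two strings $\bot_PP$ and $\top_PP$. Here $\bot_P$ and $\top_P$ are new symbols that are respectively smaller and larger than all ordinary letters. Ordinary letters are ordered by their first appearance. We store all nonempty prefixes of all these strings in a list, sorted by comparing from the last character backwards. The prefixes of texts are \emph{marked}, and the marked elements are also linked to each other in list order. A text prefix ends with $P$ if and only if it lies between $\bot_PP$ and $\top_PP$.

The list is divided into consecutive \emph{chunks} of $O(\log^3n)$ elements. Using (T3), each chunk has a \emph{global label}, and each element has a \emph{local label} within its chunk. Thus two elements can be compared in constant time. We keep two instances of (T1). The first stores the global labels of the chunks that contain a marked element. The second stores, for each marked element, a fixed identifier of its chunk followed by its local label. Arrays map labels back to chunks and elements.

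\subsection{Queries}
To answer $\Report(P)$ we look for one marked element between $\bot_PP$ and $\top_PP$. This interval consists of at most two partial chunks and a run of whole chunks, so $O(1)$ queries to the instances of (T1) suffice. If we find a marked element, we follow the links in both directions until we leave the interval. Each element visited inside the interval is the end of one occurrence. The total time is $O(\log(2+\log_B\log n)+\occ)$.

\subsection{Updates}
An $\Update$ inserts $O(1)$ elements in the list. We first locate their positions and then restore the labels.

\paragraph{Finding the Position}
Using (T2), we give an element $X$ the color $c$ when it is extended to $Xc$. The elements that end with $c$ are consecutive in the list, and they are ordered in the same way as the elements of color $c$. So if $X'$ is the nearest element of color $c$ before $X$, then $Xc$ belongs immediately after $X'c$. If there is no such $X'$, then $Xc$ belongs immediately before the first element that ends with $c$, which we keep in a hash table. An element that ends with a new ordinary letter goes immediately before the $\top$-symbols. A new $\bot$-symbol goes first, and a new $\top$-symbol goes last. A second instance of (T2) finds the marked neighbors of a new marked element. All of this takes expected $O(\log\log n)$ time.

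\paragraph{Maintaining the Chunks}
Inserting an element into a chunk, or deleting one, changes $O((\log\log n)^2)$ local labels. Including the updates to (T1), this takes expected $O(B(\log\log n)^3)$ time.

To keep the chunks small, divide the list insertions into rounds of $K=\lceil\log^2n\rceil$. At the start of a round, select a largest chunk. This takes constant time if the chunks are kept in lists by size, since sizes change by one at a time. If the chunk has more than $K$ elements, we do the following in the background during the round.
\begin{enumerate}
\item Insert an empty chunk after it. We compute the $O(\log^2n)$ changes of global labels and apply them one at a time, first the increases from right to left and then the decreases from left to right. The new chunk receives its label last. The labels are in increasing order after every step, so queries remain correct.
\item Move the last element of the selected chunk to the front of the new chunk, and repeat this until $K$ elements have been moved.
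\end{enumerate}
The background work takes expected $O(B(\log\log n)^3)$ time per list insertion.

Regard a chunk of size $s$ as a cup with $\max\{0,s/K-1\}$ units of water. A round removes one unit from the fullest cup, or empties it, and the insertions of the round add at most one unit in total. By (T4), all chunks have size $O(K\log n)=O(\log^3n)$. There are $O(n/K)$ chunks, so allocating each of them at full capacity during initialization uses $O(n\log n)$ space.

The update time is $O(B(\log\log n)^3)$. For $t_u\geq(\log\log n)^4$, choose $B=\lfloor\min\{t_u^{1/4},\log n\}\rfloor$. Then the update time is $O(t_u)$ and the query time is $O(\log(2+\log\log n/\log t_u))$, which proves Theorem~\ref{thm:strings}(b).

\section{Conclusion and Future Work}
We have determined the optimal query time of dynamic range reporting in one dimension for every update time of at least $\log\log U$. The same trade-off holds for interleaved string indexing for every update time of at least $(\log\log n)^4$. Interleaved streams therefore cannot be indexed in real time, although a single stream with uninterrupted queries can.

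Two questions remain. First, our lower bound on the query time does not grow beyond $\Omega(\log\log\log U)$ when updates are faster than $\log\log U$. We do not know whether both operations can take $o(\log\log U)$ time. Second, our string lower bound uses many texts, and our upper bound does not remove expired characters. We have thus not settled whether a sliding window over a single text, as in~\cite{BFGPS23}, can serve arbitrarily many interleaved patterns in constant time per character.

\end{document}
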